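# Convex cocompact hyperbolic 3–manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the fundamental group of every closed hyperbolic 3–manifold has a finite index subgroup that embeds as a convex cocompact subgroup of the mapping class group of a closed surface. As a corollary, every closed hyperbolic 3–manifold is finitely covered by the base of a surface bundle with $\delta$–hyperbolic fundamental group. Up to finite covers, this answers the closed 3–dimensional case of a question of Kent and Leininger.

## 1 Introduction

The theory of convex cocompact subgroups of mapping class groups, begun by B. Farb and L. Mosher [FM], takes Kleinian groups as its model. A finitely generated subgroup of $\mathrm{Mod}(F)$ is convex cocompact when its orbit map to the curve complex is a quasiisometric embedding [KL1, Ham]. We will use two other characterizations.

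**Theorem** (Farb–Mosher [FM], Hamenstädt [Ham]). *For $F$ closed, a subgroup of $\mathrm{Mod}(F)$ is convex cocompact if and only if its $\pi_1(F)$–extension is $\delta$–hyperbolic.*

**Theorem** (Bestvina–Bromberg–Kent–Leininger [BBKL]). *A subgroup of $\mathrm{Mod}(F)$ is convex cocompact if and only if it is finitely generated, undistorted, and purely pseudo-Anosov.*

One may ask whether the Kleinian groups themselves occur. A. Kent and C. Leininger [KL2] found a representation of the figure–eight knot group in a mapping class group under which exactly the hyperbolic elements become pseudo-Anosov. They call such a representation *type–preserving*, and pose the following.

**Question 1** ([KL2, Question 4]). For which hyperbolic $n$–manifolds does the fundamental group have a type–preserving representation in a mapping class group?

Their construction depends on special features of the figure–eight monodromy. We show that, for closed 3–manifolds, no special features are needed.

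**Theorem 1** (Virtual convex cocompactness). *Let $M$ be any closed hyperbolic 3–manifold. There are a finite cover $M'$ of $M$, a closed surface $F$, and an injective homomorphism $\pi_1(M')\to\mathrm{Mod}(F)$ with convex cocompact image.*

In particular, this homomorphism is type–preserving. The first theorem quoted above gives the following.

**Corollary 2** (Hyperbolic bundles). *Every closed hyperbolic 3–manifold has a finite cover that is the base of a surface bundle whose total space is a closed aspherical 5–manifold with $\delta$–hyperbolic fundamental group.*

**Corollary 3** (Kleinian groups). *Every convex cocompact Kleinian group has a finite index subgroup isomorphic to a convex cocompact subgroup of a mapping class group.*

*Proof.* By a theorem of R. Brooks [Bro], the group has a quasiconformal deformation contained in a cocompact lattice. It is undistorted there, and undistorted subgroups of convex cocompact groups are convex cocompact. ∎

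The surface subgroups of $\pi_1(M')$ are carried along. The quasifuchsian ones [KM] become convex cocompact. The virtual fibers become purely pseudo-Anosov groups that are distorted, and so not convex cocompact.

We do not know whether the finite cover is necessary, and we have no useful bound on the genus of $F$. Our argument does not treat cusped manifolds or dimensions above three.

### 1.1 Historical notes and other approaches

M. Bridson [Bri] showed that hyperbolic 3–manifold groups embed in mapping class groups, by way of right-angled Artin groups, but those embeddings do not preserve type. Leininger and S. Schleimer [LS] found almost isometric copies of $\mathbb H^n$ in Teichmüller spaces, without a cocompact group action. The recent paper [DDLRS] lists the existence of convex cocompact surface subgroups as open.

Our starting point is the "dancing" representation of [KL2], which grew from an observation of A. Wright. If $f$ is a fixed–point-free homeomorphism of $S$, then $x\mapsto(x,fx)$ gives a representation of the fundamental group of its mapping torus. Wright asked for such an $f$ on a closed surface with every curve filling with its image. T. Aougab, D. Futer, and S. Taylor [AFT] showed that these two demands are in tension, and Futer [Fu] ruled out periodic $f$. We avoid Wright's question by using many dancers on a large cover.

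Several other ideas are borrowed. Iterated branched covers of families go back to Atiyah [At] and Kodaira [Ko]. Branching along a locus that meets every flat is a device of N. Brady [Bra]. Lemma 8 is a form of Greendlinger's lemma, compare [DGO]. The last step establishes a flaring condition in the sense of [BF], by a compactness argument familiar from quasi-Anosov dynamics [Ma].

### 1.2 Sketch of the proof of Theorem 1

We may assume that $M$ fibers with fiber $S$ and monodromy $f$. Each $g$ in $G=\pi_1(M)$ acts on $\widetilde S$ as a lift of a power of $f$, called its degree. As $x$ moves in $\widetilde S$, the point $gx$ is a *dancer*. A periodic family of dancers that never collide gives a representation of a finite index subgroup of $G$.

The obstructions to convex cocompactness are, roughly, pairs of lines $(\gamma,c)$ such that no dancer crosses $c$ while $x$ travels along $\gamma$. Dancers of degrees $0$ and $k$ together cross every such pair when $k$ is large, but they collide at the fixed points of $f^k$. The main task is to discard enough dancers to prevent all collisions while keeping enough crossings.

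We keep a very sparse random set $Y$ of dancers of degree $k$, and all dancers of degree $0$ that do not collide with them. The randomness lives in quotients of finite index subgroups of $G$ in which closed orbits are killed, so that colliding dancers receive the same random label (Section 3). An $n\times n$ piece of $\gamma\times c$ offers about $n^2$ independent chances of a crossing, while there are only $e^{O(n)}$ such pieces. A lemma about traces in $\mathrm{SL}_2$ shows that enough dancers of degree $0$ survive (Section 4).

We then take two successive double covers, branching over just one lift of each dancer of degree $k$ (Section 5). This disposes of curves that enclose two dancers moving in parallel. Finally, no two dancers ever lie on a common leaf, so a fold in a curve persists forever in one direction of time. This converts the crossings into exponential growth of lengths (Section 6).

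## 2 Flat geometry

### 2.1 The mapping torus

By [Ag], which builds on [KM, BW, Wi], we may pass to a finite cover and assume two things: $M$ is the mapping torus of a pseudo-Anosov homeomorphism $f$ of a closed oriented surface $S$, and $G=\pi_1(M)$ is the fundamental group of a compact special cube complex. Both properties pass to further covers.

Give $\widetilde S$ the singular flat structure in which $f$ stretches horizontally by $\lambda>1$. Identify $G$ with the group of lifts of powers of $f$, and write $\deg g=j$ if $g$ covers $f^j$. Let $K=\pi_1(S)$ be the kernel of $\deg$, and fix $\tau$ of degree $1$. The formula $g(z,t)=(gz,t-\deg g)$ defines a cocompact isometric action on $\widetilde M=\widetilde S\times\mathbb R$ with the metric
$$\lambda^{2t}dx^2+\lambda^{-2t}dy^2+dt^2$$
of [CT]. We call $t$ the *height*, and transport it to $\mathbb H^3$ by an equivariant quasiisometry. A subset of $G$ is *periodic* if it is the intersection of a level set of $\deg$ with a union of cosets of a finite index normal subgroup.

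A *leaf* in $\widetilde S$ includes all prongs of any singularity on it. The vertical and horizontal leaves form real trees $T_{\rm v}$ and $T_{\rm h}$, metrized by $|dx|$ and $|dy|$, on which $K$ acts freely. Distinct leaves of one foliation share no endpoint at infinity. Every half-leaf is dense in every finite cover of $S$.

A path is *monotone* if its images in both trees never backtrack. Flat geodesics are monotone. We write $H$ and $V$ for the lengths of the images in $T_{\rm v}$ and $T_{\rm h}$, and call $H+V$ the length of the path. A *line* is a biinfinite monotone path parametrized by length. Lines are uniform quasigeodesics, and the space of lines is compact modulo $K$. Two lines *cross* if their four endpoints are distinct and linked. Each nontrivial $w$ in $K$ has a flat *axis*, which we choose equivariantly, and translation lengths $H(w)$ and $V(w)$.

Applying a power of $\tau$ makes any rectangle nearly square. So rectangles without interior singularities have bounded area, and we scale the metric to make this bound $1/100$. For the same reason, only finitely many $G$–conjugacy classes in $K$ have $H(w)V(w)$ below a given number. Passing to one more cover, we assume that
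$$H(w)V(w)\ge1\quad\text{for all nontrivial } w \text{ in } K. \tag{2.1}$$

### 2.2 Lines

**Lemma 4.** *Let $\sigma$ be a monotone segment or an axis, with increasing length coordinates $x$ and $y$ on its images in the two trees. Given $o$ in $\widetilde S$, let $a$ and $b$ be the coordinates of the points of these images closest to $o$. Then $(a-x(z))(y(z)-b)\le1/100$ for all $z$ in $\sigma$.*

*Proof.* Suppose both factors are positive. Take regular leaves crossing $\sigma$ at coordinates $a'\in(x(z),a)$ and $b'\in(b,y(z))$. The points $o$ and $z$ and the two ends of $\sigma$ occupy all four intersections of the resulting half-planes, so the leaves meet. Two such vertical and two such horizontal leaves bound a rectangle without singularities, and the bound follows. The case of negative factors is symmetric. ∎

For $\eta\ge1$, a monotone segment is *$\eta$–horizontal* if $H>\eta$ and $V<1/\eta$, and *$\eta$–vertical* if $V>\eta$ and $H<1/\eta$. A monotone path is *$\eta$–balanced* if it contains neither kind of segment. Each of its subsegments of length $2\eta$ then has $H,V\ge1/\eta$.

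A path is *$\eta$–mixed* if its image under some power of $\tau$ contains both kinds. If an axis, or a segment with $H>0$, is not $\eta$–mixed, then some $\tau$–translate of it is $\lambda\eta$–balanced. Indeed, take the last translate containing no $\eta$–horizontal segment.

**Lemma 5.** *The $\eta$–balanced paths in $\widetilde S\times\{0\}$ are uniform quasigeodesics in $\widetilde M$.*

*Proof.* Let $\sigma$ be an $\eta$–balanced segment. By Lemma 4, the points of $\sigma$ with coordinates $x=a$ and $y=b$ are a bounded distance apart. As functions of $(o,t)$, the coordinate $a$ is 1–Lipschitz where $t\ge0$, and $b$ is 1–Lipschitz where $t\le0$. So they define a coarsely Lipschitz retraction of $\widetilde M$ to $\sigma$. ∎

**Lemma 6.** *Given $\eta\ge1$ and a nonempty periodic $Z\subset K$, there is $\eta'\geq\eta$ with the following property. Suppose that a line $\gamma$ contains an $\eta'$–horizontal segment with midpoint $m$, and that a line $c$ contains a segment of length at most $2\eta$ with $V\ge1/\eta$ and midpoint $m'$. Then for some $h$ in $Z$, the line $h\gamma$ crosses $c$ and $d(hm,m')\le\eta'$. The same holds with the two foliations, or the two lines, interchanged.*

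*Proof.* Otherwise, take a limit of counterexamples modulo a finite index normal subgroup of $K$ preserving $Z$. The limit of $\gamma$ lies in a horizontal leaf, and its $Z$–translates accumulate on every regular horizontal leaf. One of these leaves crosses the limit of $c$. Crossing is an open condition, so this is a contradiction. ∎

When $Z=K$, we write $\eta^+$ for this constant.

**Lemma 7.** *For all sufficiently large $k$ the following holds. If $w$ in $K$ is nontrivial with axis $\gamma$, there is $\kappa$ of degree $k$ such that $\kappa\gamma$ crosses $\gamma$ and no element of $\langle w\rangle\kappa$ fixes a point of $\widetilde S$.*

*Proof.* Conjugate by a power of $\tau$ so that $V(w)/H(w)$ is within a factor $\lambda^2$ of $\lambda^k$. By (2.1), both $V(w)$ and $\lambda^kH(w)$ are at least $\lambda^{k/2-1}$. Measure $x$ and $y$ along $\gamma$ in units of $H(w)$ and $V(w)$, so that $w$ translates by $(1,1)$. By (2.1), Lemma 4 still holds in these units. Choose the origin so that $\gamma$ passes through $z_0=(0,0)$ and $z_1=(x_1,\frac12)$ with $x_1\le\frac12$.

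For large $k$, the part of $\gamma$ within $1/100$ of $y=\frac14$ contains a segment of flat length one with $V\ge\frac12$. The part within $1/100$ of $x=\frac34$ contains a segment whose $\tau^k$–image is $2^+$–horizontal. Lemma 6 gives points $m'$ and $m$ of these segments and $\kappa$ of degree $k$ such that $\kappa\gamma$ crosses $\gamma$ and $d(\kappa m,m')\le2^+$.

Suppose that $w^j\kappa$ fixes $o$. It expands $T_{\rm v}$ and contracts $T_{\rm h}$ by $\lambda^k$, so
$$d_{\rm v}(o,m)\le\frac{d_{\rm v}(m,w^j\kappa m)}{\lambda^k-1},\qquad d_{\rm h}(o,w^j\kappa m)\le\frac{d_{\rm h}(m,w^j\kappa m)}{\lambda^k-1}.$$
For large $k$, the coordinates $(a,b)$ of $o$ are therefore within $(|j|+3)/100$ of $(\frac34,j+\frac14)$. Let $z=w^{\lfloor j/2\rfloor}z_1$ if $j\le0$, and $z=w^{\lceil j/2\rceil}z_0$ if $j\ge1$. The two factors in Lemma 4 then have the same sign and absolute value at least $1/6$, a contradiction. ∎

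Set
$$\eta_1=\lambda\cdot2^+,\qquad\eta_2=\eta_1^+,\qquad\eta_3=\eta_2^+,\qquad\eta_4=\lambda^2\eta_3.$$
Call a line *level* if it is $\eta_4$–balanced. We now fix $k$, satisfying Lemma 7 and large compared with all constants introduced so far. In statements about heights, "about" means up to an error independent of $k$. By Lemma 5, a geodesic of $\mathbb H^3$ joining two points of an $\eta_4$–balanced path stays at height about $0$.

Let $\mathcal O$ be the set of elements of degree $k$ that fix a point of $\widetilde S$. It is a finite union of conjugacy classes, since $f^k$ has finitely many fixed points.

## 3 Killing closed orbits

Let $R\ge20$. A *hairpin of depth $R$* is a geodesic segment $[p,q]\subset\mathbb H^3$ such that $d(v'p,q)\le1$, where $v'$ is a nonzero power of an element of $\mathcal O$ whose axis is at distance at least $R$ from $p$.

The translation length of $v'$ is large, because height is coarsely Lipschitz. So a hairpin has three parts. The first is an *arm* running in to the axis. The second is a *turn* along the axis, over which the height changes by about $|\deg v'|\ge k$. The third is an arm that fellow travels the $v'$–image of the first.

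**Lemma 8.** *Let $v$ in $\mathcal O$ have axis $A\subset\mathbb H^3$. Suppose that $v\in G_v<G$ and that $d(gA,A)\ge10R$ for all $g$ in $G_v-\langle v\rangle$. Let $L$ be the normal closure of $v$ in $G_v$. If $g$ in $L$ preserves no $G_v$–translate of $A$ and $d(gp,q)\le1$, then $[p,q]$ contains a hairpin of depth $R$ about one of these translates.*

*Proof.* Write $g$ as a product of the least possible number $\nu\ge2$ of elements of stabilizers of these translates. We induct on $\nu$.

There is a map to $\mathbb H^3/G_v$ of a disk with $\nu$ holes. The outer boundary consists of the long side $[p,q]$ and the short side $[q,gp]$, and the holes map to powers of the closed geodesic $A/\langle v\rangle$. Triangulate with $\nu+2$ vertices and straighten. There are $3\nu$ triangles, so the area is at most $3\pi\nu$.

Let $\rho$ be the distance to the closed geodesic. One of the intervals $[R,2R]$ and $[3R,4R]$ misses the values of $\rho$ on the short side. After a small perturbation, the coarea formula gives a regular value $r$ in that interval whose level set has image of length less than $10\nu/R$.

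Each component of $\{\rho<r\}$ maps into an embedded tube. It therefore meets at most one hole, since otherwise we could merge two holes and reduce $\nu$. So at least $\nu-1$ components of the level set separate the holes into two nonempty sets. One of them has length less than $20/R\le1$.

This component is not a circle, for so short a loop in the tube is null-homotopic, and capping it off would reduce $\nu$. It is therefore an arc with endpoints $p'$ and $q'$ on the long side. It cuts off a disk that misses the short side and has between $1$ and $\nu-1$ holes. This gives $g'$ in $L$ with $d(g'p',q')\le1$, and $g'\ne1$ by minimality. If $g'$ preserves a translate of $A$, then $[p',q']$ is a hairpin, since $\rho(p')\ge R$. Otherwise we apply induction. ∎

**Proposition 9.** *For each $R$ there is a finite family $L_1,\dots,L_m$ of subgroups of $G$, closed under conjugation, such that:*

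1. *$\mathcal O\subset L_1\cup\dots\cup L_m$;*
2. *if $g$ in $L_i\cap K$ is nontrivial, then every geodesic $[z,gz]$ in $\mathbb H^3$ contains a hairpin of depth $R$;*
3. *each $L_i$ is the kernel of a linear representation over $\mathbb Z$ of a finite index subgroup of $G$.*

We call this a *family of depth $R$*.

*Proof.* For each conjugacy class in $\mathcal O$, we find a representative $v$ and a finite index $G_v$ as in Lemma 8 such that $G_v/L$ is linear over $\mathbb Z$. The conjugates of these subgroups $L$ then form the family. Part (2) follows from Lemma 8, since nontrivial powers of $v$ have nonzero degree.

Let $X$ be the special cube complex, and identify $\widetilde X$ with $\mathbb H^3$ by an equivariant quasiisometry. Choose a $v$–invariant edge path $A^*$. Choose $D$ so that any hyperplane at distance more than $D$ from $A$ misses $A^*$ and has convex hull at distance more than $10$ from $A$.

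A shortest path from $A^*$ to a vertex crosses only boundedly many hyperplanes that come within $D$ of $A$, as these pass near its initial point. So there is $D'$ such that every vertex farther than $D'$ from $A$ is separated from $A^*$ by a hyperplane $W$ with $D<d(W,A)\le D'$. There are finitely many such $W$ modulo $v$. We may assume that $R>D'$.

Quasiconvex subgroups of $G$ and their double cosets are separable [HW, Mi]. So there is a finite index $G_v$ satisfying the hypothesis of Lemma 8 such that each of these $W$ is *far*, meaning at distance more than $D$ from every $G_v$–translate of $A$.

The group $G_v/L$ acts geometrically on $\mathbb H^3/L$. By Lemma 8, an essential geodesic loop in $\mathbb H^3/L$ can be shortened by a definite amount by deleting a hairpin or a power of a closed lift of $v$. This gives a linear isoperimetric inequality, so $G_v/L$ is hyperbolic.

Next, a segment $[x,y]$ at distance more than $10$ from all translates of $A$ projects to a shortest path in $\mathbb H^3/L$. If not, choose $g\neq 1$ in $L$ minimizing $d(x,gy)$. By Lemma 8, the segment $[y,gy]$ runs along a translate of $A$ for about the translation length of $v$ or more. By thinness of triangles, so does $[x,gy]$. A generator of the stabilizer of this translate then moves $gy$ closer to $x$, a contradiction. It follows that the stabilizer of a convex subcomplex of a far hyperplane, acting cocompactly on it, embeds quasiisometrically in $G_v/L$.

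Attach a disk to $\widetilde X/G_v$ along the image of $A^*$, and cut successively along the far hyperplanes. These are embedded and two-sided. By the previous paragraph, each cut is a splitting over a quasiconvex subgroup. The final piece containing the disk is simply connected, since before the disk is attached its fundamental group is $\langle v\rangle$. The other final pieces are special cube complexes with hyperbolic fundamental groups.

So $G_v/L$ has a quasiconvex hierarchy. A hyperbolic group with such a hierarchy is virtually special, by Wise's theorem [Wi] (see also the appendix of [Ag]), and is therefore linear over $\mathbb Z$ [HW]. ∎

## 4 Choosing the dancers

### 4.1 Planes and strips

Let $\Sigma_g\subset\widetilde S\times\widetilde S$ be the graph of $g$. A *plane* is a pair of lines $(\gamma,c)$, which we regard as the product $\gamma\times c$. An element $g$ *cuts* the plane if $g\gamma$ crosses $c$. In that case $\Sigma_g$ meets each bounded neighborhood of the plane in a bounded set, and its intersection number with the plane is odd.

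Let $w$ in $K$ be nontrivial with axis $\gamma$. The *strip* $(g,w)$ is the part of the plane $(\gamma,g\gamma)$ between $\Sigma_g$ and $\Sigma_{gw}$, and its degree is $\deg g$. An element $h$ *cuts* the strip if it cuts the plane, and $\Sigma_h$ misses the boundary of the strip and has odd intersection number with the strip. We record two facts.

- **(S1)** If $g\kappa$ cuts $(g,w)$, then so do the distinct elements $gw^j\kappa w^{-j}$. This holds because the strip is periodic.
- **(S2)** If $\kappa\gamma$ crosses $\gamma$ and no element of $\langle w\rangle\kappa$ has a fixed point, then some $gw^j\kappa$ cuts $(g,w)$. This holds because translates of the strip tile the plane.

A plane is *level* if both of its lines are, and *special* if it becomes level after a power of $\tau$ is applied to both lines. A strip is *special* if it has degree $0$ and its plane is special. This section is devoted to the following.

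**Theorem 10** (The dancers). *There is a periodic set $Y$ of degree $k$ such that $Z=K-Y\mathcal O^{-1}$ is nonempty and:*

1. *every special plane and every special strip is cut by an element of $Y$;*
2. *every other plane is cut by an element of $Z$, unless both of its lines lie in leaves of the same foliation;*
3. *every other strip of degree $0$ or $k$ is cut by an element of $Z$.*

We call the elements of $K-Y\mathcal O^{-1}$ the *survivors*. They form a periodic set that grows as $Y$ shrinks.

### 4.2 Good crossings

An element $g$ of degree $k$ is *clean* for a level plane $(\gamma,c)$ if it cuts the plane and there is no $v$ in $\mathcal O$ for which $v^{-1}g\gamma$ shares an endpoint with $c$. This depends only on the endpoints of $g\gamma$ and $c$. In $\widetilde M$, we picture the quasigeodesics $\gamma\times\{0\}$ and $g^{-1}c\times\{k\}$, joined by a vertical *connector* at the place where $\gamma$ and $g^{-1}c$ cross.

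**Lemma 11.** *Cleanness is an open condition, and every level plane has a clean element.*

*Proof.* Suppose that $g$ cuts but is not clean. Then for some $v$ in $\mathcal O$, the element $v^{-1}$ moves points far out on a ray of $\gamma\times\{0\}$ close to $g^{-1}c\times\{k\}$. The geodesic from such a point to its image follows the axis of $v$ while the height changes by about $k$. Away from the connector, its height is about $0$ or about $k$. So the axis passes near the connector. This confines $v$ to a finite set, locally uniformly in the plane, and openness follows.

The level planes modulo $K\times K$ form a compact space, on which $\mathbb R^2$ acts by reparametrization. By openness, it suffices to find a clean element for one plane in each minimal set.

Call $h$ in $K$ *tangent* if $h\gamma$ shares an endpoint with $c$. Lemma 6 and the choice of $k$ give a cutting element of degree $k$ for every level plane. If the plane has no tangent elements, this element is clean.

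Suppose instead that every plane in the minimal set has a tangent element. By Baire's theorem, there is a nonempty open subset on which one can be found with $d(h\gamma(0),c(0))$ bounded. Every orbit returns to this subset at a coarsely dense set of times in $\mathbb R^2$, while a single $h$ accounts only for times near a diagonal. So there are infinitely many tangent elements, and two of them match the same pair of endpoints. That endpoint of $\gamma$ is then fixed by a primitive $w$ in $K$.

Sliding toward it, we obtain a plane in the minimal set for which $\gamma$ has the endpoints of $w$ and $c$ has those of some $h\gamma$, with $h$ in $K$. Its tangent elements are $h\langle w\rangle$. If $\kappa$ is given by Lemma 7, then $h\kappa$ is clean. ∎

By compactness, there is a $K$–invariant open set $\mathcal U$ of clean pairs $(g\gamma,c)$ with two properties. Its closure is compact modulo $K$ and consists of clean pairs, and every level plane has some $g$ with $(g\gamma,c)\in\mathcal U$. Call such $g$ *good*. For good $g$, the lines $g\gamma$ and $c$ diverge uniformly away from their crossing.

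**Lemma 12.** *There is $R_0$ such that, for any family of depth at least $R_0$, distinct good elements for a level plane lie in distinct left cosets of each $L_i$.*

*Proof.* Suppose that $g\ne g'$ are good and $g^{-1}g'\in L_i$. Let $z$ be the foot of the connector of $g'$ on $\gamma\times\{0\}$. The geodesic $[z,g^{-1}g'z]$ follows $\gamma\times\{0\}$ to the connector of $g$, and then follows $g^{-1}c\times\{k\}$, up to a final piece of bounded length. It contains a hairpin.

The turn of the hairpin changes the height by at least about $k$. So for large depth, the turn lies near the connector of $g$, the arms follow the two lines, and the hairpin element is $v^{-1}$ for some $v$ in $\mathcal O$. Thus $v^{-1}\gamma$ fellow travels $g^{-1}c$ for a long distance starting near the connector, where $v$ has bounded displacement. If this happened at arbitrarily large depths, a limit would be a pair in the closure of $\mathcal U$ that is not clean. ∎

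A periodic set $Y$ of degree $k$ is *ample* if each of its conjugates contains

- a good element for every level plane, and
- a good element cutting $(g,w)$, whenever $g$ is in $K$ and the axis of $w$ is level.

An ample set satisfies part (1) of Theorem 10. The set of all elements of degree $k$ is ample, by Lemma 11 and (S2).

### 4.3 Random refinement

Fix a compact fundamental domain $\mathcal D$ for $K$ and a number $D$ larger than its diameter. For a line $\gamma$, choose *samples* $\gamma_j$ in $K$ with $\gamma(jD)\in\gamma_j\mathcal D$. These are distinct, and the steps $\gamma_j^{-1}\gamma_{j+1}$ lie in a fixed finite set.

A *row of length $n$* is a set $\{ya_jy':1\le j\le n\}$ with $y,y'$ in $G$. Here $a_j$ is a sequence of samples, or of inverses of samples, or one of finitely many sequences $w^j\kappa w^{-j}$ that may be specified in advance.

Lift $G$ to $\mathrm{SL}_2(\mathbb C)$. Nontrivial elements have trace outside $[-2,2]$. So, by reducing the ring generated by the matrix entries, we obtain homomorphisms $\chi\colon G\to\mathrm{SL}_2(\mathbb F_q)$ with $q$ arbitrarily large, under which no element of a given finite subset of $G-\{1\}$ has trace $0$ or $2$.

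Suppose we are given a family $\{L_i\}$, such a $\chi$, and *labels* $\epsilon_i\colon G/L_i\to\mathrm{SL}_2(\mathbb F_q)$ that factor through finite quotients. The associated *refinement* of $Y$ is
$$Y'=\{g\in Y:\epsilon_i(gL_i)=\chi(g)\text{ for all }i\}.$$
Say that $h$ is *$i$–exposed* if $\epsilon_i(hL_i)^{-1}\chi(h)$ has the same trace as some element of $\chi(\mathcal O)$. The point of the construction is that
$$h=gv^{-1}\ \text{ with } g\in Y' \text{ and } v\in\mathcal O\cap L_i\quad\Longrightarrow\quad h\text{ is $i$–exposed}. \tag{4.1}$$
Indeed, $hL_i=gL_i$, so the matrix in question is $\chi(v)^{-1}$.

**Proposition 13** (Refinement). *Let $Y$ be ample, let $\{L_i\}$ have depth at least $R_0$, and let $\delta>0$. If $q$ is sufficiently large, then for any $\chi$ and all sufficiently large $n$ there are labels such that $Y'$ is ample and, for each $i$, the $i$–exposed elements of any row of length $n$ occupy fewer than $\delta n$ cosets of $L_i$.*

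*Proof.* In this proof, $e^{O(n)}$ denotes a bound $Ce^{C'n}$ in which $C'$ does not depend on $Y$ or $\chi$.

By compactness and periodicity, there is $r$ with the following property. For each conjugate of $Y$, each level plane, and each $(s,t)$, the conjugate contains a good element $c_s\kappa\gamma_t^{-1}$ with $|\kappa|\le r$. Moreover, this element remains good for every level plane with the same samples within $r$ of $s$ and $t$. A good element arises from boundedly many $(s,t)$. So $n$ consecutive samples of each line determine a set of at least $c_1n^2$ good elements, for some $c_1>0$.

A strip with level axis and period greater than a fixed multiple of $n$ contains such an $n\times n$ window far from its boundary, and the corresponding elements cut the strip. For each remaining strip, take a good cutting element $g\kappa$ in the conjugate of $Y$. Use the elements $gw^{je}\kappa w^{-je}$ for $1\le j\le n^2$, where $e$ is chosen so that they stay in that conjugate.

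Conjugating back, we obtain *test sets* in $Y$ such that $Y'$ is ample if it meets them all. By Lemma 12, the elements of a test set lie in distinct cosets of each $L_i$. Up to left and right translation, there are $e^{O(n)}$ test sets and rows, and for large $n$ we may translate them to consist of words of length at most $n^4$.

Consider the $e^{O(n)}$ elements $a^{-1}a'$, where $a$ and $a'$ belong to one of these translated sets. Suppose such an element lies in the domain of the representation defining $L_i$ but not in $L_i$. Then its matrix differs from the identity in some entry, by an integer with $O(n^4)$ prime factors. Some prime of size $e^{O(n)}$ divides none of these integers.

Reducing modulo this prime gives a normal subgroup $G'$ of index $e^{O(n)}$ such that elements of a test set or row that are distinct modulo $L_i$ remain distinct modulo $L_iG'$. This applies to all translates, because the family is closed under conjugation. We may assume that $G'$ lies in $\ker\chi$ and that $Y$ is periodic under $G'$.

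Choose the labels independently and uniformly on the sets $G/L_iG'$. The probability that $Y'$ misses a given test set is at most
$$(1-q^{-3m})^{c_1n^2}.$$
Let $\nu$ be the number of conjugacy classes in $\mathcal O$. At most $q^2+q$ elements of $\mathrm{SL}_2(\mathbb F_q)$ have a given trace. So the probability that $\delta n$ given elements in distinct cosets are all $i$–exposed is at most
$$\big(\nu/(q-1)\big)^{\delta n}.$$
These events depend on the translations only modulo $G'$, and a row has at most $2^n$ subsets. So there are $e^{O(n)}$ events. If $q$ is large, and then $n$ is large, with positive probability none occurs. ∎

Proposition 13 says nothing about a row that occupies few cosets. For these we use traces.

**Lemma 14.** *Let $a_1,a_2,a_3,b_1,b_2,b_3$ be in $\mathrm{SL}_2(\mathbb F_q)$. Suppose that no $a_i^{-1}a_j$ or $b_i^{-1}b_j$ with $i\ne j$ has trace $2$. Then the nine traces $\mathrm{tr}(a_ib_j)$ are not all equal to the same nonzero number.*

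*Proof.* Suppose they are. The trace form on $2\times2$ matrices is nondegenerate and has rank one between the span of the $a_i$ and the span of the $b_j$. So the dimensions of these spans sum to at most $5$, and we may assume that the $b_j$ span at most a plane.

The $b_j$ also lie in an affine hyperplane missing $0$, so they are collinear. The determinant is quadratic on their line and equals $1$ at three distinct points, so it is constant. Hence $b_1^{-1}b_2-I$ is nilpotent, and $b_1^{-1}b_2$ has trace $2$. ∎

**Lemma 15.** *Given an ample $Y$ and $\delta>0$, there are an ample $Y''\subset Y$ and an integer $n$ with the following property. For any lines $\gamma,c$ and any $y,\kappa,y'$ in $G$, there are at most $\delta n^2$ pairs $1\le s,t\le n$ with $yc_s\kappa\gamma_t^{-1}y'\in Y''\mathcal O^{-1}$.*

*Proof.* Fix a family of depth $R_0$. By the Kővári–Sós–Turán theorem [KST], there is $T$ such that a bipartite graph with no $K_{3,3}$ and at least $T$ vertices on each side has density at most $\delta/(3m\nu)$.

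Refine $Y$ using the constant $\delta/(3mT)$, and let $n$ be the row length. Refine again with the same family. This time choose $\chi$ so that no element of $\mathcal O$ has trace $0$, and no $\gamma_s^{-1}\gamma_t$ with $0<|s-t|\le n$ has trace $2$ for any line $\gamma$. Let $Y''$ be the result. By (4.1), each element of $Y''\mathcal O^{-1}$ is $i$–exposed in both refinements, for a single $i$.

Fix $i$. Partition the values of $t$ according to the coset $\gamma_t^{-1}y'L_i$. For each class, partition the values of $s$ according to the coset $yc_s\kappa\gamma_t^{-1}y'L_i$. This divides the square into boxes on which the coset is constant.

Apply the first refinement to the rows with $s$ fixed. It shows that boxes with fewer than $T$ values of $t$ contain at most $\delta n^2/3m$ exposed pairs in all. The same holds for boxes with fewer than $T$ values of $s$.

On each remaining box, the label of the second refinement is constant. By Lemma 14, the pairs exposed in that refinement form a union of $\nu$ graphs with no $K_{3,3}$. So they have density at most $\delta/3m$. Summing over $i$ completes the proof. ∎

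### 4.4 Proof of Theorem 10

We begin with all elements of degree $k$ and refine in three steps. Every set produced is ample, so part (1) holds throughout. Our statements about rows are invariant under conjugation, and the survivors have finitely many conjugates. So we may freely apply a power of $\tau$ to both lines of a plane.

**Step 1.** Refine with a family of depth $R_0$ and a small $\delta$, and let $n_1$ be the row length. We claim the following for $\eta\in\{\eta_1,\eta_2\}$.

$(*)$ *If one line of a plane contains an $\eta$–balanced segment of length $Dn_1$, and the other is not $\eta^+$–balanced, then a survivor cuts the plane.*

Say the segment lies in $c$. By Lemma 6, there is a fixed $t$ such that each sample $c_s$ well inside the segment gives a cutting element $c_s\kappa\gamma_t^{-1}$. Here $\kappa$ lies in a finite set independent of $n_1$. So a definite proportion of some row consists of cutting elements.

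These lie in distinct cosets of each $L_i$. Otherwise, a geodesic between two samples of the segment would contain a hairpin, whereas its height is about $0$. If $\delta$ is small, they are not all exposed, and (4.1) proves $(*)$. In particular, the set of survivors is nonempty.

**Step 2.** Consider a plane that is not cut by a survivor, and whose lines do not lie in leaves of the same foliation. Apply Lemma 6 to the set of survivors. The lines cannot lie in leaves of different foliations. So one of them has a segment with $HV=1$, and after applying a power of $\tau$ we have $H,V\in[1/\lambda,\lambda]$ on it. Two more applications of Lemma 6 show that both lines are $B$–balanced, for a uniform $B$.

Suppose that every segment of $c$ with $HV=(Dn_1)^2$ is $2^+$–mixed. The powers of $\tau$ involved are bounded in terms of $B$. Every unit segment has $H\ge\frac12$ or $V\ge\frac12$. So Lemma 6 provides, for every $(s,t)$, a cutting element $c_s\kappa\gamma_t^{-1}$ with $\kappa$ in a fixed finite set $\mathcal K\subset K$. Apply Lemma 15 with $\delta<1/|\mathcal K|$. All such planes are now cut by survivors.

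Otherwise, after applying a power of $\tau$, the line $c$ contains an $\eta_1$–balanced segment of length at least $Dn_1$. By $(*)$, the line $\gamma$ is $\eta_2$–balanced. By $(*)$ again, $c$ is $\eta_3$–balanced. This proves part (2) in a stronger form:

$(**)$ *A plane not cut by a survivor either has both lines in leaves of one foliation, or has a $\tau$–translate with both lines $\eta_3$–balanced.*

**Step 3.** We claim that only finitely many $G$–conjugacy classes of $w$ occur among the strips in part (3) that are not yet cut by survivors. Suppose instead that there is a sequence of such strips $(g,w)$ with $H(w)V(w)\to\infty$. Let $\gamma$ be the axis of $w$. After applying powers of $\tau$ and passing to a subsequence, one of the following holds.

- The axis is level, and $\deg g=k$. Choose a basepoint midway across the strip.
- The axis contains a $\lambda\eta_3$–horizontal segment $\sigma$ and a $\lambda\eta_3$–vertical segment $\sigma'$, of bounded length and a bounded distance apart. Choose a basepoint midway across the strip, with first coordinate in $\sigma'$.
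- The axis contains such segments, and the distance from $\sigma'$ to $\langle w\rangle\sigma$ tends to infinity. Choose a basepoint of the strip in $\sigma'\times g\langle w\rangle\sigma$.

In each case the basepoints are increasingly far from the boundary. Take a limit modulo the period of the survivors. The limiting plane satisfies neither alternative of $(**)$, so a survivor cuts it. This survivor also cuts the strips far along the sequence, a contradiction.

For each remaining $w$, let $w_0$ be its primitive root. For strips of degree $k$, let $\kappa$ be the inverse of the element that Lemma 7 provides for $w_0$. For nonspecial strips of degree $0$, the axis is mixed, and Lemma 6 provides $\kappa$ in $K$ with $\kappa\gamma$ crossing $\gamma$. By (S2) and (S1), after multiplying $\kappa$ by a power of $w$, all the elements $gw^j\kappa w^{-j}$ cut $(g,w)$. They have degree $0$.

For a sufficiently deep family, these elements lie in distinct cosets of each $L_i$. Otherwise $\kappa^{-1}w^j\kappa w^{-j}$ lies in some member of the family, with $j\ne0$. A geodesic from a suitable point to its image under this element follows the axis of $w$ in $\mathbb H^3$ and then the $\kappa^{-1}$–image of that axis, apart from pieces of bounded length. It contains a hairpin.

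If the hairpin is deep enough, its element $v'$ carries one of these two axes to one of them. So $v'$ either has degree $0$ or lies in $\kappa^{-1}\langle w_0\rangle$ or $\langle w_0\rangle\kappa$. But $v'$ has nonzero degree and fixes a point of $\widetilde S$, which the choice of $\kappa$ forbids.

Refine once more, using such a family, these finitely many sequences as additional rows, and $\delta<1/m$. Each of these rows now contains a survivor, which proves part (3). ∎

## 5 Two double covers

Fix $Y$ and $Z$ as in Theorem 10.

**Lemma 16.** *If $g\ne h$ are in $Y\cup Z$ and $x$ is in $\widetilde S$, then $gx$ and $hx$ do not lie on a common leaf.*

*Proof.* Otherwise $h^{-1}g$ preserves the leaf through $x$. Its degree is not $0$, since $K$ acts freely on both trees. So we may assume that $g\in Y$ and $h\in Z$. Then $h^{-1}g$ or its inverse contracts the leaf and has a fixed point. Hence $h\in Y\mathcal O^{-1}$, a contradiction. ∎

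### 5.1 The first cover

Choose a finite index normal subgroup $N$ under which $Y$ and $Z$ are periodic. Let $K'=N\cap K$ and $S'=\widetilde S/K'$. The sets $Zx$ and $Yx$ project to disjoint finite subsets of $S'$ that vary continuously with $x$. We may assume that both have even cardinality. An element $u$ of $N$ carries the configuration for $x$ to that for $ux$, since $ugu^{-1}\in K'g$. This is the dancing representation.

As $\widetilde S$ is contractible, there is a continuous family of double covers $F_1(x)\to S'$ branched over $Zx$. Their universal covers form a plane bundle $E_1$ over $\widetilde S$. The map $E_1\to\widetilde S\times\widetilde S$ has local degree two along the preimages of the $\Sigma_h$ with $h$ in $Z$.

For $g$ in $Y$, the preimage of $\Sigma_g$ is a disjoint union of sections, which we call *sheets*. Each dancer in $K'\backslash Y$ has two lifts to the family $F_1(x)$. Label them $+$ and $-$. This gives each sheet a sign.

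Consider the lifts to $E_1$ of the maps $(u,u')\in N\times N$ with $\deg u=\deg u'$. A finite index subgroup $\Gamma_1$ of this group preserves signs. Its degree zero part acts cocompactly on $E_1$.

### 5.2 Lifts of planes and strips

The circles at infinity of the fibers of $E_1$ are canonically identified. A *lift* of a plane $(\gamma,c)$ is a pair of points at infinity that are joined, in the fiber over each $x$ in $\gamma$, by a path projecting to a line with the endpoints of $c$. A *lift* of a strip $(g,w)$ is a pair of sections over $\Sigma_g$ and $\Sigma_{gw}$ that are joined, over each point of the axis, by a path projecting to a monotone segment. These paths are uniform quasigeodesics.

Nearby fibers are related by uniform quasiisometries that move projections to $\widetilde S$ a bounded distance. So an $n\times n$ square in a lifted plane or strip gives a *boundary loop* in $E_1$ of length $O(n)$. It consists of two of the paths above and two paths over $\gamma$, and it projects to within a bounded distance of the boundary of the square. A long piece of a lifted strip also has a boundary loop, with two sides along the given sections.

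A sheet over a cutting element *cuts* the lift if it has odd linking number with all sufficiently large boundary loops. This may be tested on any boundary loop that has the crossing well inside it. The linking number of $\Sigma_g$ with a projected loop is the sum of the linking numbers of the sheets over $g$. So if $g$ in $Y$ cuts a plane or strip, then some sheet over $g$ cuts any given lift.

Let $N'<N$ be normal of finite index in $G$, and let $K''=N'\cap K$. Given a function $\varsigma\colon K''\backslash Y\to\{\pm\}$, call a sheet over $g$ *active* if its sign is $\varsigma(g)$.

**Proposition 17.** *There are $N'$ and $\varsigma$ such that every lift of a special plane or special strip is cut by an active sheet.*

*Proof.* We argue as in Proposition 13. Modulo $\Gamma_1$, we need only consider the images of level planes under finitely many powers of $\tau$.

Given an $n\times n$ square in a lift, ampleness provides at least $c_2n^2$ elements of $Y$ that cut near the middle of the square. Their graphs stay at distance at least $c_2n$ from its boundary, for some $c_2>0$. Choose a cutting sheet over each. Modulo $\Gamma_1$, the boundary loops fall into $e^{O(n)}$ classes of uniformly close loops. For large $n$, the sheets chosen for one loop cut every lift with a boundary loop in the same class.

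This handles planes, and strips whose period exceeds a fixed multiple of $n$. The lifts of the remaining special strips fall into $e^{O(n)}$ orbits. For each, choose cutting sheets over $n^2$ of the elements of $Y$ provided by (S1).

Since $G$ is linear over $\mathbb Z$, we may choose $N'$ of index $e^{O(n)}$ so that the elements of $Y$ in each of these collections are distinct modulo $N'$. The group $\Gamma_1$ preserves signs and acts on $K''\backslash Y$ through a group of order at most $[G:N']^2$. So there are $e^{O(n)}$ conditions in all. For a uniformly random $\varsigma$, each fails with probability at most $2^{-c_2n^2}$. ∎

### 5.3 The second cover

Pull $F_1(x)$ back to $S''=\widetilde S/K''$, obtaining $F_1'(x)$. Each point of $Yx$ in $S''$ has exactly one active lift to $F_1'(x)$. Let $F(x)\to F_1'(x)$ be a continuous family of double covers branched over these lifts. The universal covers $\widetilde F(x)$ form a plane bundle $E_2$, and $E_2\to E_1$ is branched along the active sheets. Identify each $F(x)$ with a fixed closed surface $F$.

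A finite index subgroup of $N'$ lifts to this family, and the lifts form an extension by a finite group of deck transformations. Since $\mathrm{Mod}(F)$ is virtually torsion-free, we obtain a finite index subgroup $G_0<G$ acting on the family, and a homomorphism
$$\Delta\colon G_0\to\mathrm{Mod}(F).$$

Lifts of planes and strips to $E_2$ are defined as before.

**Corollary 18.** *No strip of degree $0$ or $k$ lifts to $E_2$. No plane lifts to $E_2$, unless both of its lines lie in leaves of the same foliation.*

*Proof.* A loop in $E_2$ bounds a disk, and the projections of this disk meet the branch loci with even multiplicity. So the projected loop links each $\Sigma_h$ with $h$ in $Z$ evenly, and links each active sheet evenly, whenever it is disjoint from them.

Apply this to large boundary loops. A plane or strip that lifts to $E_2$ is cut by no element of $Z$, and its induced lift to $E_1$ is cut by no active sheet. Now apply Theorem 10 and Proposition 17. ∎

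## 6 Convex cocompactness

### 6.1 Folds

Pull the flat structure back to $F(x)$. We regard a branch point $p$ of $\widetilde F(x)\to\widetilde S$ as a section of $E_2$. It lies over $\Sigma_{g_p}$ for some $g_p$ in $Y\cup Z$.

By Lemma 16, a leaf through $p$ contains no other branch point, and so it double covers a leaf through $g_px$. Call the complementary components of a leaf its *sides*. There are two sides at $p$ over each side $d$ of the leaf through $g_px$.

A geodesic *folds* at $p$ over $d$ if its two ends lie in these two sides. It then passes through $p$. Folding is an open condition on the endpoints. A geodesic with no folds, for either foliation, projects to a monotone path.

**Lemma 19** (Folds persist). *Let $x(s)$ be a monotone path, and let $d$ be a side of a leaf through $g_px(s_0)$. Consider the geodesics that fold at $p$ over $d$ at time $s_0$, keeping their endpoints at infinity fixed. Either they all fold at $p$ for every $s\ge s_0$, or they all do so for every $s\le s_0$.*

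*Proof.* Since $g_px(s)$ is monotone, it misses $d$ either for all $s\ge s_0$ or for all $s\le s_0$. Assume the former. Let $d(s)$ be the side of its leaf that contains $d$. These sides increase with $s$.

Branch points accumulate everywhere at infinity. So it suffices to show that branch points $r$ and $r'$ lying in the two sides over $d$ continue to lie in the two sides over $d(s)$.

At any time $s$, the point $r$ is off the leaf through $p$, by Lemma 16. Let $z$ be a point of $[p,r]$ just after it leaves that leaf, and define $z'$ similarly using $r'$. The segment $[z,r]$ is at positive transverse distance from the leaf. So at nearby times $r$ and $z$ lie in the same side, as do $r'$ and $z'$. There is no other branch point near $[p,z]$ or $[p,z']$. So at nearby times the sides of $z$ and $z'$ are read off in the double cover branched at $p$ alone.

If the desired condition holds at $s$, then $z$ and $z'$ project into $d(s)$ and lie in opposite sides. Since $d(s)\subset d(s')$ for $s'>s$, the condition holds at slightly later times.

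If it holds at times $s'$ increasing to $s$, then $z$ and $z'$ project into $d(s')\subset d(s)$. They lie in different sides at time $s$, for otherwise a compact path joining them off the leaf would persist at nearby times. So the condition holds at $s$, and hence at all later times. ∎

**Proposition 20.** *If $u$ in $G_0$ is nontrivial, then $\Delta(u)$ fixes no nontrivial conjugacy class in $\pi_1(F)$.*

*Proof.* Suppose first that $\deg u\ne0$. Then $u$ is pseudo-Anosov on $S''$, and its powers have cyclic centralizers in $G$ that meet $K$ trivially.

If $u$ were reducible on $S''$ punctured at $Zx$, a reducing curve would bound a disk containing two punctures. Then some lift of a power of $u$ would preserve two graphs $\Sigma_h$ and $\Sigma_{h'}$ with $h\ne h'$ in $Z$. So $h^{-1}h'\in K$ would commute with a power of $u$, which is impossible. Thus $u$ is pseudo-Anosov on the punctured surface, and therefore on the closed surface $F_1'$, since every puncture is a branch point.

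The same argument applies to $F_1'$ punctured at the active points. It works because distinct active points lie over distinct points of $Yx$ in $S''$, and all elements of $Y$ have the same degree. So $\Delta(u)$ is pseudo-Anosov.

Now suppose that $\deg u=0$ and that a lift $\tilde u$ to $E_2$ commutes with a nontrivial $\alpha$ in $\pi_1(F)$. Let $x(s)$ run along the axis $\gamma$ of $u$. At each time, the axis of $\alpha$ has finitely many folds modulo $\alpha$.

The set of folds present at all times after $s$ increases with $s$, and its cardinality modulo $\alpha$ is periodic in $s$. So this set is constant. The same holds in reverse time. By Lemma 19, the set of all folds is independent of $s$.

If there are no folds, the endpoints of $\alpha$ give a lift of a plane $(\gamma,c)$ to $E_2$. This contradicts Corollary 18, as $\gamma$ does not lie in a leaf.

Otherwise, let $p$ and $q$ be consecutive branch points at which the axis folds. They remain consecutive at all times, and $[p,q]$ projects to a monotone segment. In particular, $w=g_p^{-1}g_q$ is nontrivial. Some product of a nonzero power of $\tilde u$ and a power of $\alpha$ fixes both $p$ and $q$. So $w$ commutes with a power of $u$, and is an element of $K$ with axis $\gamma$. Then $p$ and $q$ give a lift of the strip $(g_p,w)$, again contradicting Corollary 18. ∎

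### 6.2 Flaring

For a measured lamination $\mu$ on $F$, let $H_x(\mu)$ and $V_x(\mu)$ be its intersection numbers with the vertical and horizontal foliations of $F(x)$. For $b=(x,t)$ in $\widetilde M$, set
$$\ell_b(\mu)=\lambda^tH_x(\mu)+\lambda^{-t}V_x(\mu).$$
This is the length of $\mu$ in the $\ell^1$ flat metric at $b$. It is continuous, positive for $\mu\ne0$, and satisfies $\ell_{ub}(\Delta(u)\mu)=\ell_b(\mu)$.

The projection to $\widetilde S$ of a geodesic in $\widetilde M$ is monotone. To see this, let $l$ be a regular vertical leaf. Closest point projection in $T_{\rm h}$ defines a retraction of $\widetilde M$ to $l\times\mathbb R$. It does not increase length, and it strictly shortens any path that leaves $l\times\mathbb R$ and returns. The same holds for horizontal leaves.

**Proposition 21.** *For every biinfinite geodesic $b(s)$ in $\widetilde M$ and every $\mu\ne0$, the function $\ell_{b(s)}(\mu)$ is unbounded.*

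*Proof.* Suppose that it is bounded, and write $b(s)=(x(s),t(s))$.

We first show that no leaf of $\mu$ folds at any time. Otherwise, a set $\mathcal W$ of leaves of positive measure folds at some $p$ over some $d$ at time $s_0$. By Lemma 19, we may assume that these folds, and all their $\pi_1(F)$–translates, persist for $s\ge s_0$.

By Poincaré recurrence, almost every leaf $l$ in $\mathcal W$ has a biinfinite sequence of such translated folds. Orient the leaves in $\mathcal W$ from one side at $p$ to the other, and let $\alpha(l)p$ be the next such fold after $p$. At all later times, the segments between consecutive folds tile these leaves. So
$$\ell_{b(s)}(\mu)\ge\frac12\int_{\mathcal W}d_{b(s)}\big(p,\alpha(l)p\big)\,d\mu(l).$$
Some $\alpha\ne1$ occurs on a set of positive measure, and its conjugacy class has bounded length for all $s\ge s_0$.

The ray passes uniformly close to infinitely many orbit points $u_jb_0$, and only finitely many conjugacy classes have bounded length at $b_0$. So some nontrivial element of $G_0$ fixes the class of $\alpha$. This contradicts Proposition 20.

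Thus every leaf of $\mu$ projects, at every time, to a line. The projections at two given times are a bounded distance apart. Intersection numbers are averages of the asymptotic rates at which leaves cross the foliations, and for leaves without folds these rates may be computed from the projections. Hence $H=H_{x(s)}(\mu)$ and $V=V_{x(s)}(\mu)$ are independent of $s$.

If $H$ and $V$ are both positive, then $t(s)$ is bounded. So $x(s)$ traces a line $\gamma$. This line does not lie in a leaf, since otherwise $b$ would be a geodesic of bounded height in a hyperbolic plane foliated by horocycles of constant height. Any leaf of $\mu$ now gives a lift of a plane $(\gamma,c)$, contradicting Corollary 18.

By symmetry, it remains to treat $V=0$. A leaf of $\mu$ then projects, at all times, to a fixed line $c$ in a horizontal leaf. Suppose that $x(s_1)$ and $x(s_2)$ lie on different horizontal leaves. Since $c$ is dense in $S'$, there is $h$ in $Z$ such that $hx(s_1)$ and $hx(s_2)$ lie on opposite sides of $c$. Join long segments of the leaf of $\mu$ at these two times by paths far from $hx([s_1,s_2])$. This is a loop in $E_2$ whose projection links $\Sigma_h$ oddly, which is impossible.

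So $b$ lies in a hyperbolic plane with metric $\lambda^{2t}dx^2+dt^2$. On any geodesic in this plane, $t$ is unbounded above. Then $\ell_{b(s)}(\mu)=\lambda^{t(s)}H$ is unbounded, a contradiction. ∎

### 6.3 Proof of Theorem 1

We can now prove the main theorem, in the following form.

**Theorem 1.** *The homomorphism $\Delta\colon G_0\to\mathrm{Mod}(F)$ is injective and has convex cocompact image.*

*Proof.* By Proposition 20, the homomorphism $\Delta$ is injective and its image is purely pseudo-Anosov. By [BBKL], it remains to show that the image is undistorted.

The group $G_0$ acts cocompactly on $\widetilde M$, and the space of projective measured laminations is compact. So Proposition 21 provides $T$ such that
$$\max_{|s|\le T}\ell_{b(s)}(\mu)\ge2\,\ell_{b(0)}(\mu) \tag{6.1}$$
for every $\mu$ and every geodesic segment $b\colon[-T,T]\to\widetilde M$. Indeed, a sequence of counterexamples with $T\to\infty$, normalized by $\ell_{b(0)}(\mu)=1$, would converge to a bounded one.

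Fix a basepoint $b_0$ and a simple closed curve $\alpha$. Given $u$ in $G_0$, let $b\colon[0,n]\to\widetilde M$ be a geodesic from $b_0$ to $ub_0$. By cocompactness, $\ell_b(\alpha)$ has a positive lower bound independent of $b$.

Starting at the midpoint and applying (6.1) repeatedly, we see that the maximum of $\ell_{b(s)}(\alpha)$ on $[0,n]$ is at least $2^{n/2T}/C$, for a constant $C$. By (6.1), this maximum is attained within $T$ of an endpoint. For large $n$, that endpoint is $n$. After enlarging $C$,
$$\ell_{b_0}\big(\Delta(u)^{-1}\alpha\big)=\ell_{ub_0}(\alpha)\ge2^{n/2T}/C.$$
Each generator of $\mathrm{Mod}(F)$ changes lengths by a bounded factor. So the word length of $\Delta(u)$ is bounded below by a linear function of $n$, and the image of $\Delta$ is undistorted. ∎
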